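# The dimension growth of harmonic functions characterises virtually nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H^k$ be the space of harmonic functions of growth degree at most $k$ on a finitely generated group. If the group is virtually nilpotent, then $\dim H^k$ is bounded by a polynomial in $k$. We prove the converse for all finitely generated groups, with a gap: for every other group, $\dim H^k\ge e^{c\sqrt k}$ for all large $k$. We also prove, in a sharp form, Tointon's conjecture that only virtually cyclic groups have a finite-dimensional space of harmonic functions of polynomial growth.

## 1. Introduction

Let $G$ be a finitely generated group with word length $|\cdot|$. Let $\mu$ be a symmetric, finitely supported probability measure whose support generates $G$. A function $f:G\to\mathbb R$ is *harmonic* if $f(g)=\sum_y\mu(y)f(gy)$ for all $g$. Write $H^k(G,\mu)$ for the space of harmonic functions with $f(g)=O((1+|g|)^k)$.

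### Previous results

Following Colding and Minicozzi [CM], Kleiner [Kl] proved that each $H^k$ is finite dimensional when $G$ has polynomial growth. This is the main step in his proof of Gromov's theorem. For such groups $\dim H^k$ is bounded by a polynomial in $k$ (Hua and Jost [HJ]), and its exact value is known [Al, MPTY].

Meyerovitch and Yadin [MY] conjectured that the following are equivalent:

- (a) $G$ is virtually nilpotent;
- (b) $\dim H^k<\infty$ for all $k$;
- (c) $\dim H^k<\infty$ for some $k\ge1$.

They proved this for virtually solvable groups and for linear groups. Perl and Yadin [PY] proved an analogue for connected groups.

To my knowledge, the only converse known for all finitely generated groups concerns functions of unrestricted growth. Tointon [To] proved that the space of *all* harmonic functions is finite dimensional only if $G$ is virtually cyclic. He conjectured that the same holds for $\bigcup_kH^k$ [To, Conjecture 1.3], and proved this for elementary amenable groups and for non-amenable groups.

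### New results

Let $\operatorname{par}(k)=\exp\big((\pi\sqrt{2/3}+o(1))\sqrt k\big)$ be the number of partitions of $k$. Dimensions are allowed to be infinite.

**Theorem A.** *A finitely generated group $G$ is virtually nilpotent if and only if $\dim H^k(G,\mu)$ is bounded by a polynomial in $k$. More precisely:*

1. *If $G$ is not virtually nilpotent, then $\dim H^k(G,\mu)\ge \operatorname{par}(k)$ for all large $k$.*
2. *If $\dim H^k(G,\mu)\le k^d$ for a single pair of integers $d\ge1$ and $k\ge(d+1)^{2d+2}$, then $G$ is virtually nilpotent.*

For $s\ge1$ put
$$k_s=1+\operatorname{lcm}(1,\dots,s).$$

**Theorem B.** *Suppose that no finite-index subgroup of $G$ has a torsion-free nilpotent quotient of class greater than $s$. If $\dim H^{k_s}(G,\mu)<\infty$, then $G$ is virtually nilpotent.*

**Corollary C (Tointon's conjecture).** *Let $G$ be infinite. If $G$ is virtually cyclic, then $\dim H^k=2$ for all $k\ge1$. Otherwise $\dim H^k\ge2k+1$ for all $k\ge2$.*

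The bound is attained by $\mathbb Z^2$. In particular, functions of quadratic growth already detect virtually cyclic groups.

Let $\gamma_1=G$ and $\gamma_{j+1}=[G,\gamma_j]$. Every infinite finitely generated group carries a non-constant harmonic function of at most linear growth [Kl, ST]. The next theorem is a higher-order version of this fact.

**Theorem D.** *If $\gamma_{s+1}$ is infinite, then some $f\in H^{k_s}(G,\mu)$ does not factor through $G/\gamma_{s+1}$.*

The degrees $k_1=2$ and $k_2=3$ cannot be lowered, as torsion-free nilpotent groups of class $s+1$ show.

**What remains open.** We do not prove the full Meyerovitch–Yadin conjecture. Theorem B gives (b)⇒(a) unless the finite-index subgroups of $G$ have torsion-free nilpotent quotients of unbounded class. In that case we obtain only the bound in Theorem A. Our method also does not reach linear growth.

### Method

Suppose that all harmonic functions of degree at most $k_s$ are polynomials. A compactness argument, combined with a positivity lemma in an enveloping algebra, gives $\ell^2$ bounds for derivatives of all orders of the heat semigroup (§§3–4). We then show that the heat kernel conditioned on $\gamma_{s+1}$ converges in operator norm to a non-zero operator with $\gamma_{s+1}$-invariant range (§5). This forces $\gamma_{s+1}$ to be finite.

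Extracting harmonic functions from almost invariant vectors goes back to Mok and to Korevaar and Schoen; see [Kl, ST]. The use of positivity in the augmentation ideal is inspired by Ozawa's work, for example [Oz]. The limit in §5 is modelled on the Kazhdan projection.

## 2. Preliminaries

Passing to a finite-index subgroup does not preserve finite support. So in §§2–5 we assume only that $\mu$ is *courteous*: it is symmetric, its support generates $G$, and it has a finite exponential moment. Scalars are real. Constants $C$ may depend on $G$, on $\mu$ and on the integer parameters in use.

### The algebra and its filtration

Let $\mathcal A$ be the convolution algebra of sums $a=\sum_g a_g g$ such that
$$\|a\|_{(r)}=\sum_g|a_g|(1+|g|)^r<\infty\quad\text{for all }r\ge0.$$
It acts on $\ell^2(G)$, and on functions of polynomial growth, by $(af)(g)=\sum_ha_hf(gh)$. This action commutes with left translations. The adjoint of $a$ is $a^*=\sum a_gg^{-1}$. An unadorned $\|\cdot\|$ denotes the $\ell^2$ norm or the operator norm. Put $\Delta=1-\mu\in\mathcal A$.

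Fix a finite symmetric generating set $S$. For a word $w=(x_1,\dots,x_m)\in S^m$ put $D_w=(x_1-1)\cdots(x_m-1)$, and define
$$\mathcal I^m=\sum_{|w|=m}\mathcal AD_w,\qquad \|\nabla^mv\|^2=\sum_{|w|=m}\|D_wv\|^2 .$$

Let $I$ be the augmentation ideal of $\mathbb RG$, so that $I^m=\sum_{|w|=m}\mathbb RG\,D_w$. The space $P^m=P^m(G)$ of *polynomials of degree at most $m$* consists of the functions killed by $I^{m+1}$. We set $P^{-1}=0$.

The pairing $(a,f)\mapsto(af)(e)$ identifies $P^m$ with the dual of $\mathbb RG/I^{m+1}$. Hence $P^m$ is invariant under left and right translations and under inversion. It can also be described as the space of functions all of whose $(m+1)$-fold left differences vanish. Here a left difference of $f$ is a function $g\mapsto f(hg)-f(g)$.

**Lemma 2.1 (Taylor expansion).** *For each $m\ge1$ there are a finite-dimensional complement $W$ of $I^m$ in $\mathbb RG$ and linear maps $T_m:\mathcal A\to W$ and $R_w:\mathcal A\to\mathcal A$ such that*
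$$a=T_ma+\sum_{|w|=m}(R_wa)D_w,\qquad \|T_ma\|_{(r)}+\sum_w\|R_wa\|_{(r)}\le C\|a\|_{(m+r)}.$$
*Moreover:*

1. *If $D_wf$ is bounded for all $|w|=m$, then $f(g)=O((1+|g|)^m)$. This applies in particular to $f\in P^m$.*
2. *$\mathcal I^m=\ker T_m$ is a two-sided $*$-ideal, and $\mathcal A/\mathcal I^m=\mathbb RG/I^m$.*

*Proof.* Write $g=x_1\cdots x_n$ with $n=|g|$, and expand $\prod_i(1+(x_i-1))$. Group the terms having at least $m$ factors according to their last $m$ factors. This gives
$$g=\sum_{j<m}\ \sum_{i_1<\dots<i_j}D_{(x_{i_1},\dots,x_{i_j})}+\sum_{i_1<\dots<i_m}x_1\cdots x_{i_1-1}D_{(x_{i_1},\dots,x_{i_m})}.$$
There are $O((1+n)^m)$ terms. The first sum lies in the finite-dimensional space $W_0=\operatorname{span}\{D_w:|w|<m\}$. Choose a complement $W$ of $W_0\cap I^m$ in $W_0$, and move the component in $W_0\cap I^m$ into the second sum. Extending linearly to $\mathcal A$ gives the expansion and the bounds. Statement 1 follows because $f(g)=(gf)(e)$.

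For $f\in P^{m-1}=W^*$ we have $(af)(e)=((T_ma)f)(e)$. So the annihilator of $P^{m-1}$ in $\mathcal A$ is $\ker T_m$. It contains $\mathcal I^m$ by definition, and it is contained in $\mathcal I^m$ by the expansion. Statement 2 now follows from the invariance properties of $P^{m-1}$. ∎

It follows that $\mathcal I^{i+j}=\mathcal I^i\mathcal I^j=\sum_{|w|=j}\mathcal I^iD_w$ and that $\mathcal I^m=\sum_{|w|=m}D_w\mathcal A$. For $v,v'\in\ell^2(G)$ we have
$$\|av\|\le C\|a\|_{(m)}\|\nabla^mv\|\qquad(a\in\mathcal I^m),\tag{1}$$
$$|\langle D_wv,D_wv'\rangle|\le\|\nabla^{j+1}v\|\,\|\nabla^{j-1}v'\|\qquad(|w|=j\ge1).\tag{2}$$
For (2), move the first factor of $D_w$ across the inner product. Taking $v'=v$ gives the first inequality below. The second follows from it by the usual convexity argument.
$$\|\nabla^jv\|^2\le C\|\nabla^{j-1}v\|\|\nabla^{j+1}v\|,\qquad \|\nabla^jv\|\le C\|v\|^{1-j/m}\|\nabla^mv\|^{j/m}\quad(0\le j\le m).\tag{3}$$
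Finally, $\Delta=\frac12\sum_g\mu(g)(g-1)^*(g-1)$. Hence $\Delta\in\mathcal I^2$ and $\|\Delta^{1/2}v\|\asymp\|\nabla v\|$.

### The graded Lie algebra

Let $\mathfrak g=\mathfrak g(G)=\bigoplus_{j\ge1}\mathfrak g_j$, where $\mathfrak g_j=(\gamma_j/\gamma_{j+1})\otimes\mathbb R$. This graded Lie algebra is generated by $\mathfrak g_1$. Quillen's theorem [Qu] identifies
$$U=\bigoplus_{j\ge0} U_j,\qquad U_j=I^j/I^{j+1}=\mathcal I^j/\mathcal I^{j+1},$$
with the enveloping algebra of $\mathfrak g$. The class of $g\in\gamma_j$ corresponds to the class of $g-1$.

We have $U_iU_j=U_{i+j}$, and the induced involution satisfies $X^*=-X$ for $X\in\mathfrak g$. Since the support of $\mu$ generates $G$, the class of $\Delta$ in $U_2$ is
$$\delta=-\sum_iX_i^2$$
for some basis $(X_i)$ of $\mathfrak g_1$.

The next three sections prove the following statement.

**Theorem 2.2.** *Let $\mu$ be courteous and let $s\ge1$. If $\mathfrak g_{s+1}=0$ and $H^{k_s}(G,\mu)\subset P^{k_s}(G)$, then $\gamma_{s+1}$ is finite.*

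Call an integer $m>1$ *admissible* if $j$ divides $m-1$ for all $j\le s$. The least admissible integer is $k_s$.

## 3. A positivity lemma

**Lemma 3.1.** *Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ be a finite-dimensional graded Lie algebra generated by $\mathfrak g_1$, with enveloping algebra $U$. Let $\delta=-\sum X_i^2$, where the $X_i$ span $\mathfrak g_1$, and let $m$ be admissible. Suppose that a linear functional $L:U_{2m}\to\mathbb R$ satisfies*
$$L(a^*)=L(a),\qquad L(b^*b)\ge0\quad(b\in U_m),\qquad L(U_{2m-2}\delta)=0.$$
*Then $L=0$.*

*Proof.* By Cauchy–Schwarz,
$$b\in U_m,\quad L(b^*b)=0\quad\Longrightarrow\quad L(U_mb)=0.\tag{4}$$
We use induction on $\dim\mathfrak g$. If $\mathfrak g=0$, then $U_{2m}=0$. Otherwise take $z\neq0$ in the top non-zero layer $\mathfrak g_j$. This element is central. Put $r=(m-1)/j$, a positive integer.

The elements $X_iz^r$ lie in $U_m$, and
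$$\sum_iL\big((X_iz^r)^*X_iz^r\big)=L\big((z^r)^*z^r\delta\big)=0.$$
By (4), $L$ vanishes on $U_mU_1z^r=U_{2m}\cap Uz^r$.

Now suppose that $L$ vanishes on $U_{2m}\cap Uz^n$, where $2\le n\le r$. If $b\in U_m\cap Uz^{n-1}$, then $b^*b\in Uz^{2n-2}\subset Uz^n$, so $L(b^*b)=0$. By (4), $L$ vanishes on
$$U_m(U_m\cap Uz^{n-1})=U_{2m}\cap Uz^{n-1}.$$

Hence $L$ vanishes on $U_{2m}\cap Uz$. It therefore descends to the enveloping algebra of $\mathfrak g/\mathbb Rz$, where it satisfies the same hypotheses. By induction $L=0$. ∎

## 4. Derivative bounds of all orders

Assume the hypotheses of Theorem 2.2, and put $k=k_s$. We may assume that $G$ is infinite, so that $\Delta$ is injective on $\ell^2(G)$. Let
$$p_t=e^{-t\Delta}=e^{-t}\sum_{n\ge0}\frac{t^n\mu^n}{n!}.$$
This is a symmetric probability measure in $\mathcal A$.

**Proposition 4.1.** *For all $m\ge1$, $a\in\mathcal I^m$ and $t>0$,*
$$\|ap_t\|\le C_m\|a\|_{(m)}t^{-m/2}.$$

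### A module of sequences

Fix a non-principal ultrafilter on $\mathbb N$. In this section, $\lim$ denotes the limit along it.

Call a sequence $(v_n)$ in $\ell^2(G)$ *tame* if $\|\nabla^jv_n\|$ is bounded for some $j$. Call a tame sequence *null* if $\lim\|\nabla^jv_n\|=0$ for some $j$. Both conditions persist when $j$ increases. By (1), both are preserved by the termwise action of $\mathcal A$.

Let $M$ be the $\mathcal A$-module of tame sequences modulo null sequences, and let $F^0\subset M$ be the image of the bounded sequences. For $j\ge0$ put
$$F^j=\{v\in M:\mathcal I^jv\subset F^0\},\qquad F^{-j}=\mathcal I^jF^0.$$
These submodules increase with the index, and their union is $M$. They satisfy $\mathcal I^iF^j\subset F^{j-i}$ for all $i\ge0$ and $j\in\mathbb Z$.

**Lemma 4.2.** *$\Delta$ is injective on $F^k$.*

*Proof.* Let $(v_n)$ represent $v\in F^k$ with $\Delta v=0$. For each $w$ of length $k$, choose a bounded sequence $(h_{w,n})$ representing $D_wv$. Take $m$ so large that $\|\nabla^mv_n\|$ is bounded and
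$$\lim\|\nabla^m\Delta v_n\|=0,\qquad\lim\|\nabla^m(D_wv_n-h_{w,n})\|=0\quad(|w|=k).$$

Let $\xi_n$ be arbitrary unit vectors, and define
$$f(g)=\lim\langle(g-T_mg)v_n,\xi_n\rangle,\qquad \varphi_w(g)=\lim\langle gh_{w,n},\xi_n\rangle .$$
The functions $\varphi_w$ are bounded. By Lemma 2.1, the expressions defining $f$ are $O((1+|g|)^m)$ uniformly in $n$. So the action of $\mathcal A$ commutes with the limit. Since $T_m$ kills $\mathcal I^m$,
$$(af)(g)=\lim\langle gav_n,\xi_n\rangle\qquad(a\in\mathcal I^m).\tag{5}$$
Apply (5) with $a=D_u\Delta$ and with $a=D_uD_w$, where $|u|=m$. We obtain
$$\Delta f\in P^{m-1},\qquad D_wf-\varphi_w\in P^{m-1}\quad(|w|=k).$$

Let $f_1$ be any $m$-fold left difference of $f$. Such differences commute with $\mathcal A$ and kill $P^{m-1}$. So $f_1$ is harmonic, and $D_wf_1$ is bounded for $|w|=k$. By Lemma 2.1 and the hypothesis, $f_1\in H^k\subset P^k$. Therefore $f\in P^{m+k}$.

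By (5), $\lim\langle D_uv_n,\xi_n\rangle=0$ whenever $|u|=m+k+1$. Since the $\xi_n$ were arbitrary, $(v_n)$ is null. ∎

Let $E_\lambda\subset\ell^2(G)$ be the spectral subspace of $\Delta$ for the interval $[0,\lambda]$.

**Lemma 4.3.** *Suppose that $m$ is admissible and that $\Delta$ is injective on $F^m$. Then*
$$\|\nabla^jv\|\le C\lambda^{j/2}\|v\|\qquad(0\le j\le m,\ \lambda>0,\ v\in E_\lambda).\tag{6}$$

*Proof.* We first show that
$$\|\nabla^mv\|\le C\|\nabla^{m-2}\Delta v\|\qquad(v\in\ell^2(G)).\tag{7}$$
If not, there are $v_n$ with $\|\nabla^mv_n\|=1$ and $\|\nabla^{m-2}\Delta v_n\|\to0$. This sequence represents an element of $F^m$ killed by $\Delta$, so it is null. Applying the first inequality in (3) with decreasing $j$ gives $\lim\|\nabla^{m+1}v_n\|=0$.

For $a\in\mathcal I^{2m}$ put $L(a)=\lim\langle av_n,v_n\rangle$. If $b\in\mathcal I^m$ and $c\in\mathcal A$, then (1) gives
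$$|\langle bcv_n,v_n\rangle|\le\|cv_n\|\,\|b^*v_n\|\le C_b\|cv_n\|.$$
This has three consequences.

- Taking $c=D_w$ with $|w|=m$ shows that $L$ is finite.
- Taking $c=D_w$ with $|w|=m+1$ shows that $L$ vanishes on $\mathcal I^{2m+1}$.
- Taking $c=D_w\Delta$ with $|w|=m-2$ shows that $L$ vanishes on $\mathcal I^{2m-2}\Delta$.

So $L$ induces a functional on $U_{2m}$ that satisfies the hypotheses of Lemma 3.1. Thus $L=0$. This contradicts $\sum_{|w|=m}L(D_w^*D_w)=1$, and (7) follows.

Let $\alpha<\infty$ be the supremum of $\|\nabla^mv\|$ over the unit ball of $E_\lambda$. For $v$ in this ball, $\Delta v\in E_\lambda$ and $\|\Delta v\|\le\lambda$. By (7) and (3), $\alpha\le C\lambda\alpha^{1-2/m}$. Hence $\alpha\le C\lambda^{m/2}$, and (3) gives (6). ∎

We now know (6) for $j\le k$. The next two lemmas extend it to all $j$.

**Lemma 4.4.** *For $1\le i\le s$ we have $F^{-i}\subset\Delta F^{2-i}$.*

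*Proof.* Write $v\in\ell^2(G)$ as $\sum_{a\ge0}v_a$, where $v_a$ has spectral support in $(2^{-a},2^{1-a}]$. Let $|w|=i$. Since $i+1\le k$, (2) and (6) give, for $a\ge b$,
$$|\langle D_wv_a,D_wv_b\rangle|\le C2^{-(a-b)/2}\|\Delta^{i/2}v_a\|\,\|\Delta^{i/2}v_b\|.$$
Summing over $a$ and $b$ yields $\|\nabla^iv\|\le C\|\Delta^{i/2}v\|$.

Douglas's lemma [Do] says that if $\|A^*v\|\le C\|B^*v\|$ for all $v$, then $A=BR$ for some bounded operator $R$. Apply it to the bound just proved and to $\|\Delta^{1/2}v\|\le C\|\nabla v\|$. We obtain bounded operators $B_w$ and $B'_x$ with
$$D_w=\Delta^{i/2}B_w\quad(|w|=i),\qquad \Delta^{1/2}=\sum_{x\in S}(x-1)B'_x.\tag{8}$$
By the first identity, each element of $F^{-i}$ is represented by a sequence $(\Delta^{i/2}h_n)$ with $(h_n)$ bounded.

If $i\ge2$, take $y_n=\Delta^{(i-2)/2}h_n$. Its class lies in $F^{2-i}$. For even $i$ this holds because $\Delta\in\mathcal I^2$. For odd $i$ we also use the second identity in (8).

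If $i=1$, use the density of the range of $\Delta^{1/2}$ to choose $y_n$ with $\|\Delta^{1/2}y_n-h_n\|\le1/n$. Then $\|\nabla y_n\|$ is bounded, so the class of $(y_n)$ lies in $F^1$.

In both cases $(\Delta y_n)$ represents the given element. ∎

**Lemma 4.5.** *$\Delta$ is injective on $M$.*

*Proof.* Put $\overline M_j=F^j/F^{j-1}$. Then $\bigoplus_j\overline M_j$ is a $U$-module, with $U_i\overline M_j\subset\overline M_{j-i}$. We claim that $\delta$ is injective on $\overline M_j$ for all $j\ge3-s$.

First let $3-s\le j\le2$. Suppose that $v\in F^j$ and $\Delta v\in F^{j-3}$. By Lemma 4.4, $\Delta v=\Delta y$ for some $y\in F^{j-1}$. By Lemma 4.2, $v=y$. This proves the claim in this range.

Now let $j\ge3$, and use induction on $j$. Let $\bar v\in\overline M_j$ be the class of $v\in F^j$, and suppose that $\delta\bar v=0$. We show that $\mathfrak g_i\bar v=0$ for $i=s,s-1,\dots,1$ in turn. Suppose that $\mathfrak g_{>i}\bar v=0$, and let $z\in\mathfrak g_i$. The identity
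$$[X^2,z]=2X[X,z]-[X,[X,z]]$$
shows that $[\delta,z]\in U\mathfrak g_{>i}$. Hence $\delta z\bar v=0$. Since $3-s\le j-i<j$, the induction hypothesis gives $z\bar v=0$.

Thus $\mathfrak g_1\bar v=0$, which means that $\mathcal I^1v\subset F^{j-2}$. So $\mathcal I^{j-1}v\subset F^0$, that is, $v\in F^{j-1}$. This proves the claim.

By the claim, every $v\in M$ with $\Delta v=0$ lies in $F^2$. It is then zero by Lemma 4.2. ∎

*Proof of Proposition 4.1.* There are arbitrarily large admissible integers. So by Lemmas 4.3 and 4.5, (6) holds for every $j$. Split the spectrum into $[0,1/t]$ and the intervals $(2^{n-1}/t,2^n/t]$ for $n\ge1$. Then
$$\|\nabla^mp_tv\|\le Ct^{-m/2}\Big(1+\sum_{n\ge1}2^{nm/2}e^{-2^{n-1}}\Big)\|v\|.$$
Now apply (1). ∎

## 5. The conditioned heat kernel

We keep the hypotheses of Theorem 2.2. Put $K=\gamma_{s+1}$ and $N=G/K$, and write $\bar g$ for the image of $g$ in $N$. Throughout, $t$ is large, and $O(t^{-\infty})$ means $O(t^{-A})$ for every $A$.

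Since $\mathfrak g_j=0$ for $j>s$, each $\kappa\in K$ has a power $\kappa^n$, with $n\ge1$, in any given $\gamma_m$. Then
$$(1+\kappa+\dots+\kappa^{n-1})(\kappa-1)\in I^m.$$
The first factor is invertible modulo $I^m$, so $\kappa-1\in I^m$. Proposition 4.1 and its adjoint therefore give, for every $m$,
$$\|(g-g')p_t\|+\|p_t(g-g')\|\le C_m\Big(\frac{1+|g|+|g'|}{\sqrt t}\Big)^m\qquad\text{whenever }\bar g=\bar g'.\tag{9}$$

This estimate is useful only below the diffusive scale $\sqrt t$. To pass beyond that scale we use three standard facts about the nilpotent group $N$.

**(N1)** $N$ has polynomial growth, say of degree at most $d$.

**(N2)** For $x\in S$ and $n\in N$ we have $|n^{-1}\bar xn|\le C(1+|n|)^{1-1/s}$.

To see this, divide by the finite torsion subgroup and pass to the Mal'cev Lie algebra. Write it as $\bigoplus_{j\le s}V_j$, where the $V_j$ are complements in the lower central series. Guivarc'h's estimate [Gu] is $1+|n|\asymp1+\max_j\|(\log n)_j\|^{1/j}$. It follows that the $V_j$-component of $e^{-\operatorname{ad}\log n}\log\bar x$ is $O((1+|n|)^{j-1})$. Applying the estimate again gives (N2).

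**(N3)** There are $b\ge1$ and a finite set $\mathcal R\subset K$ with the following property. Every $\kappa\in K$ is a product of at most $C|\kappa|^b$ elements $uru^{-1}$, with $r\in\mathcal R$ and $|u|\le C|\kappa|^b$.

Indeed, $N$ has a finite presentation on $S$ with polynomial Dehn function [GHR]. The conjugators read from a van Kampen diagram have length bounded by a constant times its area plus its perimeter. The resulting identity holds in the free group on $S$, and hence in $G$.

Let $q_t=\sum_{\kappa\in K}p_t(\kappa)\kappa$ be the restriction of $p_t$ to $K$.

**Lemma 5.1.** *For $x\in S$ we have $\|xq_t-q_tx\|=O(t^{-\infty})$.*

*Proof.* For $n\in N$, let $\Pi_n$ be the orthogonal projection onto the functions supported on the coset $n$. Then $\Pi_ng=g\Pi_{n\bar g}$. If $a'$ is the restriction of $a\in\mathcal A$ to the coset $n$, then
$$\|a'\|=\|\Pi_ea\Pi_n\|\le\|a\|.\tag{10}$$
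Indeed, $a'$ is an orthogonal direct sum of blocks, each of which is equivalent to $\Pi_ea\Pi_n$ by a left translation.

*Step 1: a lift of left translation.* By (N2), we can choose lifts $c(n)\in G$ of $n^{-1}\bar xn$ with
$$c(e)=x,\qquad |c(n)|\le C(1+|n|)^{1-1/s}.$$
The map $g\mapsto gc(\bar g)$ carries each coset $n$ bijectively onto the coset $\bar xn$. So $(Vf)(g)=f(gc(\bar g))$ defines a unitary operator. It satisfies $\Pi_eV=\Pi_ex$ and $V\Pi_{\bar x}=x\Pi_{\bar x}$. By (10) and Duhamel's formula,
$$\|xq_t-q_tx\|=\|\Pi_e[V,p_t]\Pi_{\bar x}\|\le\int_0^t\|\Pi_ep_{t-u}[V,\mu]p_u\|\,du.\tag{11}$$
Put $R=t^{(1+1/s)/2}$. Immediately to the left of $[V,\mu]$ we insert
$$1=\sum_{|n|\le R}\Pi_n+\Pi_{>R}.$$

*Step 2: the cosets with $|n|\le R$.* Directly from the definitions,
$$\Pi_n[V,\mu]=\sum_y\mu(y)\Pi_na_{n,y},\qquad a_{n,y}=c(n)y-y\,c(n\bar y).$$
The two group elements in $a_{n,y}$ have the same image $n^{-1}\bar xn\bar y$ in $N$. Their lengths are at most $C(R^{1-1/s}+|y|)$. Also $\Pi_na_{n,y}=a_{n,y}\Pi_{\bar xn\bar y}$.

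We can therefore place $a_{n,y}$ next to whichever of $p_u$ and $p_{t-u}$ has time at least $t/2$, and apply (9). Since $R^{1-1/s}/\sqrt t=t^{-1/(2s^2)}$ and $\mu$ has all moments,
$$\|p_{t-u}\Pi_n[V,\mu]p_u\|\le C_mt^{-m/(2s^2)}$$
for every $m$. By (N1) there are only polynomially many such $n$. Their total contribution to (11) is $O(t^{-\infty})$.

*Step 3: the remaining cosets.* We use the exponential weight argument of Gaffney and Davies. Let $\rho(g)=\min(|\bar g|,R)/\sqrt t$. By the symmetry and the exponential moment of $\mu$,
$$\langle e^{-\rho}\mu e^{\rho}f,f\rangle\le\sum_y\mu(y)\cosh(|y|/\sqrt t)\,\|f\|^2\le(1+C/t)\|f\|^2.$$
Hence $\|e^{-\rho}p_ue^{\rho}\|\le e^C$ for $0\le u\le t$. Since $\rho=0$ on $K$,
$$\|\Pi_ep_u\Pi_{>R}\|\le Ce^{-R/\sqrt t}=C\exp(-t^{1/(2s)}).$$
As $\|[V,\mu]\|\le2$, this part of (11) is also $O(t^{-\infty})$. ∎

*Proof of Theorem 2.2.* Lemma 5.1 gives $\|[u,q_t]\|\le C_A|u|t^{-A}$ for all $u\in G$ and all $A$. For $r\in\mathcal R$, (9) and (10) give $\|(r-1)q_t\|=O(t^{-\infty})$. Consequently
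$$\|(uru^{-1}-1)q_t\|\le\|(r-1)q_t\|+2\|[u^{-1},q_t]\|\le C_A(1+|u|)t^{-A}.$$
The function $\kappa\mapsto\|(\kappa-1)q_t\|$ is subadditive on $K$. So (N3) gives
$$\|(\kappa-1)q_t\|\le C_A|\kappa|^{2b}t^{-A}\qquad(\kappa\in K).$$

The measure $p_t$ is the law of a product of a Poisson number of independent $\mu$-steps. Hence $\|p_t\|_{(j)}\le C_jt^j$ for every $j$. In particular, the image $\bar p_{t/2}$ of $p_{t/2}$ in $N$ gives mass at least $1/2$ to a ball of radius $Ct$. By Cauchy–Schwarz and (N1),
$$p_t(K)=\sum_{n\in N}\bar p_{t/2}(n)^2\ge C^{-1}t^{-d}.$$
The symmetric probability measures $\nu_t=q_t/p_t(K)$ on $K$ therefore satisfy, for every $A$,
$$\|(\kappa-1)\nu_t\|\le C_A|\kappa|^{2b}t^{-A},\qquad \sum_\kappa\nu_t(\kappa)|\kappa|^{2b}\le Ct^{d+2b}.\tag{12}$$

Average the first bound at time $t$ against $\nu_{2t}$, and the first bound at time $2t$ against $\nu_t$. This gives
$$\|\nu_{2t}\nu_t-\nu_t\|=O(t^{-\infty}),\qquad\|\nu_t\nu_{2t}-\nu_{2t}\|=O(t^{-\infty}).$$
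Taking the adjoint in the second estimate, we conclude that $\|\nu_{2t}-\nu_t\|=O(t^{-\infty})$. Thus $\nu_{2^n}$ converges in operator norm to an operator $Q$. By (12), $\kappa Q=Q$ for all $\kappa\in K$.

It remains to see that $Q\ne0$. If $f$ is a polynomial on $G$, then $n\mapsto f(g^n)$ is an ordinary polynomial. So bounded polynomials on $G$ are constant. By hypothesis, all bounded harmonic functions are then constant, and so $G$ is amenable [KV]. On an amenable group every probability measure has operator norm $1$. Hence $\|Q\|=1$.

The range of $Q$ thus contains a non-zero $\ell^2$ function that is constant on the cosets of $K$. Therefore $K$ is finite. ∎

## 6. Proofs of the main results

Now $\mu$ is finitely supported again. We use three published results.

**(F1)** [MY; see also PY] Let $\Gamma\le G$ have finite index. The law $\mu_\Gamma$ of the first return of the random walk to $\Gamma$ is courteous. For every $k$, restriction is an isomorphism $H^k(G,\mu)\to H^k(\Gamma,\mu_\Gamma)$.

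**(F2)** [MPTY, Theorem 1.3] If $\dim H^k(G,\mu)<\infty$, then there is a finite-index subgroup $\Gamma$ such that $f|_\Gamma\in P^k(\Gamma)$ for every $f\in H^k(G,\mu)$.

**(F3)** [Al; MPTY, Theorems 1.2 and 1.6] Let $N\le G$ be nilpotent of finite index. Then every $f\in H^k(G,\mu)$ restricts to an element of $P^k(N)$. If $G$ is infinite, then $\dim H^k(G,\mu)=\dim P^k(N)-\dim P^{k-2}(N)$.

For a finite-index subgroup $\Gamma$, let $U(\Gamma)$ be the enveloping algebra of $\mathfrak g(\Gamma)$. The Laplacian of $\mu_\Gamma$ maps $P^k(\Gamma)$ into $P^{k-2}(\Gamma)$. So (F1) and rank–nullity give
$$\dim H^k(G,\mu)\ge\dim U_k(\Gamma)+\dim U_{k-1}(\Gamma)\qquad(k\ge1).\tag{13}$$

**Proof of Theorem B.** Take $\Gamma$ as in (F2), with $k=k_s$. By (F1), $H^{k_s}(\Gamma,\mu_\Gamma)\subset P^{k_s}(\Gamma)$.

We also have $\mathfrak g_{s+1}(\Gamma)=0$. Otherwise $\Gamma/\gamma_{s+2}(\Gamma)$, modulo its torsion subgroup, would be torsion-free nilpotent of class $s+1$.

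By Theorem 2.2, $\gamma_{s+1}(\Gamma)$ is finite. Its centraliser in $\Gamma$ has finite index and is nilpotent. ∎

**Proof of Theorem A.** If $G$ is virtually nilpotent, the polynomial bound is known [HJ, MPTY]. It remains to prove statements 1 and 2.

Suppose that $\mathfrak g_c(\Gamma)\ne0$ for some finite-index subgroup $\Gamma$ and some $c\ge2$. Then $\dim\mathfrak g_1(\Gamma)\ge2$, and $\mathfrak g_j(\Gamma)\ne0$ for all $j\le c$. So there are linearly independent homogeneous elements of degrees $1,1,2,\dots,c$. By (13) and the Poincaré–Birkhoff–Witt theorem,
$$\dim H^k(G,\mu)\ge\#\Big\{(a_1,\dots,a_c)\in\mathbb Z_{\ge0}^c:\ \sum_j ja_j\le k\Big\}.\tag{14}$$

For statement 1, let $G$ not be virtually nilpotent. If the possible values of $c$ are bounded, Theorem B shows that $\dim H^k=\infty$ for all large $k$. If they are unbounded, take $c\ge k$ in (14). This gives $\dim H^k\ge\operatorname{par}(k)$.

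For statement 2, take $c=d+1$. Counting only the tuples with all $a_j\le k/c^2$, we see that the right side of (14) exceeds $(k/c^2)^c\ge k^d$. So the hypothesis forces $\mathfrak g_{d+1}(\Gamma)=0$ for every finite-index subgroup $\Gamma$. Hence no such subgroup has a torsion-free nilpotent quotient of class greater than $d$. Since $k\ge1+d!\ge k_d$, Theorem B applies with $s=d$. ∎

**Proof of Corollary C.** The virtually cyclic case follows from (F3). Suppose that $G$ is not virtually cyclic.

If some finite-index subgroup $\Gamma$ has $\dim\mathfrak g_1(\Gamma)\ge2$, then $\dim U_j(\Gamma)\ge j+1$ for all $j$. So (13) gives $\dim H^k\ge2k+1$.

Otherwise, every torsion-free nilpotent quotient of a finite-index subgroup is cyclic. In particular, $G$ is not virtually nilpotent. Theorem B with $s=1$ then gives $\dim H^2=\infty$. ∎

**Proof of Theorem D.** Put $k=k_s$ and $N=G/\gamma_{s+1}$, and let $\bar\mu$ be the image of $\mu$ in $N$. Suppose that every element of $H^k(G,\mu)$ factors through $N$. Then $H^k(G,\mu)=H^k(N,\bar\mu)$, and this space lies in $P^k(G)$ by (F3).

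Suppose that $\mathfrak g_{s+1}(G)\ne0$. Then $N$ is infinite. Choose non-zero $X\in\mathfrak g_1(G)$ and $Z\in\mathfrak g_{s+1}(G)$. The graded surjection $U(G)\to U(N)$ kills the non-zero element $X^{k-s-1}Z$ of degree $k$. By (13) and (F3),
$$\dim H^k(G,\mu)>\dim U_k(N)+\dim U_{k-1}(N)=\dim H^k(N,\bar\mu),$$
a contradiction.

So $\mathfrak g_{s+1}(G)=0$, and Theorem 2.2 shows that $\gamma_{s+1}$ is finite. ∎

## References

[Al] G. Alexopoulos, Random walks on discrete groups of polynomial volume growth, *Ann. Probab.* 30 (2002).

[CM] T. Colding and W. Minicozzi, Harmonic functions on manifolds, *Ann. of Math.* 146 (1997).

[Do] R. Douglas, On majorization, factorization, and range inclusion of operators on Hilbert space, *Proc. Amer. Math. Soc.* 17 (1966).

[GHR] S. Gersten, D. Holt and T. Riley, Isoperimetric inequalities for nilpotent groups, *Geom. Funct. Anal.* 13 (2003).

[Gu] Y. Guivarc'h, Croissance polynomiale et périodes des fonctions harmoniques, *Bull. Soc. Math. France* 101 (1973).

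[HJ] B. Hua and J. Jost, Polynomial growth harmonic functions on groups of polynomial volume growth, *Math. Z.* 280 (2015).

[Kl] B. Kleiner, A new proof of Gromov's theorem on groups of polynomial growth, *J. Amer. Math. Soc.* 23 (2010).

[KV] V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, *Ann. Probab.* 11 (1983).

[MPTY] T. Meyerovitch, I. Perl, M. Tointon and A. Yadin, Polynomials and harmonic functions on discrete groups, *Trans. Amer. Math. Soc.* 369 (2017); arXiv:1505.01175.

[MY] T. Meyerovitch and A. Yadin, Harmonic functions of linear growth on solvable groups, *Israel J. Math.* 216 (2016); arXiv:1408.6243.

[Oz] N. Ozawa, A substitute for Kazhdan's property (T) for universal non-lattices, arXiv:2207.05272.

[PY] I. Perl and A. Yadin, Polynomially growing harmonic functions on connected groups, *Groups Geom. Dyn.* 17 (2023).

[Qu] D. Quillen, On the associated graded ring of a group ring, *J. Algebra* 10 (1968).

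[ST] Y. Shalom and T. Tao, A finitary version of Gromov's polynomial growth theorem, *Geom. Funct. Anal.* 20 (2010).

[To] M. Tointon, Characterisations of algebraic properties of groups in terms of harmonic functions, *Groups Geom. Dyn.* 10 (2016); arXiv:1409.6326.
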